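\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\CM{\mathbb{C}}\def\EM{\mathbb{E}}\def\FM{\mathbb{F}}\def\HM{\mathbb{H}}
\def\KM{\mathbb{K}}\def\OM{\mathbb{O}}\def\QM{\mathbb{Q}}\def\VM{\mathbb{V}}
\def\ZM{\mathbb{Z}}
\def\CC{\mathcal{C}}\def\GC{\mathcal{G}}\def\HC{\mathcal{H}}\def\KC{\mathcal{K}}
\def\LC{\mathcal{L}}\def\NC{\mathcal{N}}\def\PC{\mathcal{P}}\def\UC{\mathcal{U}}
\def\AS{\mathsf{A}}\def\SF{\mathsf{S}}\def\TS{\mathsf{T}}
\def\BS{\mathbf{BS}}\def\Tr{\mathbf{Tr}}\def\one{\mathbf{1}}
\def\e{\varepsilon}\def\p{{}^p}\def\reg{{\mathrm{reg}}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
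\DeclareMathOperator{\Perv}{Perv}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ic}{\mathcal{IC}}\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[The full decomposition matrix of the nilpotent cone]{Soergel bimodules and the full decomposition matrix of the nilpotent cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Juteau showed that the decomposition matrix of a Weyl group is a submatrix of the decomposition matrix for equivariant perverse sheaves on the nilpotent cone. We give an algebraic description of the whole matrix, in every type and at every prime, bad primes included. Starting from the root system, we define a ring by adjoining rotations to Bott--Samelson bimodules. We prove that equivariant perverse sheaves on the nilpotent cone, over the integers or over any field, form an explicit quotient of its module category. The group algebra of the Weyl group is a corner of this ring, and the modular Springer correspondence extends to a bijection.
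\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Decomposition matrices}

Let $G$ be a simply connected semisimple complex group, with Weyl group $W$ and nilpotent cone $\NC$. Let $(\KM,\OM,\FM)$ be a sufficiently large $\ell$-modular system, with $\KM$ finite over $\QM_\ell$. For $\EM=\KM$ or $\FM$, the simple objects $\ic(x,\rho)$ of $\Perv_G(\NC,\EM)$ are indexed by the set $\mathfrak P_\EM$ of conjugacy classes of pairs with $x\in\NC$ and $\rho\in\Irr\EM A_G(x)$. Here $A_G(x)$ is the component group of the centralizer of $x$. Reducing integral forms gives a decomposition matrix $D^\NC$, indexed by $\mathfrak P_\KM\times\mathfrak P_\FM$. The matrix of any other connected reductive group with the same root system is a submatrix of this one.

Juteau \cite{J} constructed injections $\Psi_\EM:\Irr\EM W\to\mathfrak P_\EM$ and proved that
\begin{equation}\label{eq:juteau}
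d^W_{E,F}=d^\NC_{\Psi_\KM(E),\Psi_\FM(F)}.
\end{equation}
(We work over $\CM$, with the Fourier--Sato transform, as in \cite{AHJR1}.) Much of $D^\NC$ is out of reach of this formula. In type $E_8$ with $\ell=2$, it concerns $12$ columns, although each of the $70$ nilpotent orbits contributes at least one. Our aim is to replace $\OM W$ by an algebra for which both injections become bijections.

\subsection{Bimodules with rotations}\label{ss:ring}

Let $P^\vee\supset Q^\vee$ be the coweight and coroot lattices. The group ring $R=\ZM[P^\vee]$ is graded by $P^\vee/Q^\vee$. To a word $X=s_1\cdots s_n$ in the simple reflections we attach the graded $R$-bimodule
\[
R_X=R\otimes_{R^{s_1}}R\otimes_{R^{s_2}}\cdots\otimes_{R^{s_n}}R .
\]
Let $\BS$ be the category whose objects are the words, and whose morphisms are the bimodule maps of degree zero. It is monoidal under concatenation. Let $\Tr$ be the $\ZM$-linear category obtained by adjoining to $\BS$ \emph{rotations} $\tau_{X,Y}:XY\to YX$, subject to
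\begin{equation}\label{eq:rel}
\tau_{X',Y'}(f\otimes g)=(g\otimes f)\tau_{X,Y},\quad
\tau_{\emptyset,X}=1,\quad
\tau_{XY,Z}=\tau_{Y,ZX}\,\tau_{X,YZ},
\end{equation}
for $f:X\to X'$ and $g:Y\to Y'$ in $\BS$.

For each conjugacy class $C$ of $W$, choose a reduced word $X_C$ for an element of minimal length in $C$. Put
\[
\TS=\bigoplus_{C,C'}\Hom_\Tr(X_C,X_{C'}),\qquad
\theta=\sum_C\tau_{X_C,\emptyset}\in\TS .
\]
We call $\theta$ the \emph{twist}; it will be seen to be central. Let $J$ be the largest two-sided ideal of $\TS$ such that
\[
J^2=J\qquad\text{and}\qquad(\theta-1)J=0 .
\]
It exists because both conditions are stable under sums.

Finally, impose in $\Tr$ the relations
\begin{equation}\label{eq:mon}
e^\lambda\cdot1_X=1_X\quad\text{whenever $\lambda\in Q^\vee$ is fixed by every letter of $X$,}
\end{equation}
and let $\SF$ be the resulting quotient of $\TS$. We write $\e_0\in\SF$ for the identity of the empty word, and $\EM\SF$ for $\EM\otimes\SF$. These definitions involve only the root system. All modules will be right modules.

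\subsection{Main results}

\begin{theorem}\label{th:main}
The ring $\SF$ is finitely generated as a $\ZM$-module. For every principal ideal domain or field $\EM$, there is an equivalence of abelian categories
\[
\Perv_G(\NC,\EM)\ \simeq\ \mathrm{mod}\text{-}\EM\SF\ \big/\ \{M\mid MJ=0\}.
\]
\end{theorem}

Write $1\in\OM\SF$ as a sum of primitive orthogonal idempotents refining $\e_0$. Let $\e$ be the sum of those which lie in the ideal generated by $J$, and put $\AS=\e(\OM\SF)\e$.

\begin{theorem}\label{th:dec}
For every prime $\ell$ and for $\EM=\KM,\OM,\FM$, the category $\Perv_G(\NC,\EM)$ is equivalent to $\mathrm{mod}\text{-}\EM\AS$. The resulting bijections $\widehat\Psi_\EM:\Irr\EM\AS\to\mathfrak P_\EM$, for $\EM=\KM,\FM$, satisfy
\[
d^\AS_{E,F}=d^\NC_{\widehat\Psi_\KM(E),\widehat\Psi_\FM(F)} .
\]
Moreover $\e_0\AS\e_0\simeq\OM W$, and $\widehat\Psi_\EM(M)=\Psi_\EM(M\e_0)$ whenever $M\e_0\ne0$.
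\end{theorem}

Thus $D^\NC$ is the decomposition matrix of $\AS$, and \eqref{eq:juteau} is obtained by multiplying by $\e_0$. The result is structural: we do not tabulate the matrices, and a direct computation in type $E_8$ would be very large. In \S\ref{ss:labels} we show how to read off the labels $(x,\rho)$ from the algebra for the Springer rows in all types, and for the entire matrix of an adjoint exceptional group. In the other cases the labels are provided only by the equivalence.

\subsection{Related work}

For $GL_n$, Mautner \cite{Ma} identified $\Perv_G(\NC,\EM)$ with the modules over a Schur algebra, using the geometric Satake equivalence. For general $G$, Achar, Henderson, Juteau and Riche parametrized the simple objects \cite{AHJR1,AHJR2,AHJR3}. In rather good characteristic they also decomposed the category, assuming a cleanness conjecture which they verified in many cases \cite{AHJR4}. Their results on cuspidal pairs are used in Lemma \ref{lem:centre}. We know of no published algebraic description of the category, or of $D^\NC$, for all $G$ and $\ell$.

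Our proof passes through character sheaves on the group. In characteristic zero, these are described by the centre or the trace of the Hecke category \cite{BFO,BN,LNY}. The category $\Tr$ is a horizontal trace; in type $A$, see \cite{GW} for its additive analogue. The exactness statement in Proposition \ref{prop:exact} is a form of a theorem of \cite{BFO}, extended in \cite{GIT}. Section \ref{sec:trace} proves the integral versions of these results that we need. The link with bimodules is due to Taylor \cite{Ta} over a field and to Eberhardt and Eteve \cite{EE} over $\ZM$. The methods of Section \ref{sec:char} come from \cite{MV,Mi,LN}; for modular character sheaves on Lie algebras, see also \cite{Sa}.

The main new point is the passage from the group to the nilpotent cone. Character sheaves on $G$ involve the nilpotent cones of the centralizers of all semisimple elements. We show that the twist singles out the contribution of the identity. For this it matters that $J$ is defined over $\ZM$, since the argument uses primes other than $\ell$.

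\subsection{Outline}

Section \ref{sec:prelim} fixes conventions and treats the Hecke category. Section \ref{sec:char} concerns character sheaves and their germs, and Section \ref{sec:trace} identifies character sheaves with $\TS$-modules. Sections \ref{sec:mon} and \ref{sec:twist} give the geometric meaning of $\SF$ and of $J$. The two theorems are proved in Section \ref{sec:dec}.

\section{Preliminaries}\label{sec:prelim}

Fix a Borel subgroup $B=TU$. Put $r=\dim T$, $\nu=\dim U$ and $d=\dim G$, and let $\UC$ be the unipotent variety. Sections \ref{sec:char}--\ref{sec:mon} and Proposition \ref{prop:local} are proved for $G$ and its standard Levi subgroups at the same time, so that we may use induction on the semisimple rank. For a Levi subgroup we use only words in its simple reflections, and keep $R$ unchanged. Accordingly, in those places $Z^\circ=Z(G)^\circ$ may be nontrivial. Centralizers of semisimple elements are always connected.

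\subsection{Sheaves}

Coefficients are in a principal ideal domain or field $\EM$, and all functors are derived. We allow \emph{weakly} constructible complexes, whose stalks need not be finitely generated. The notation $\Perv_G(\NC,\EM)$ is reserved for the usual constructible category.

We use the following facts about weakly constructible complexes \cite[Chapters VIII, X]{KS}, \cite[Chapters 4--6]{Sch}. They are stable under direct and inverse images by algebraic maps, and these functors commute with direct sums once a stratification is fixed. If $f$ is affine, then $f_*$ is right $t$-exact for the perverse $t$-structure (Artin's theorem). The singular support of $K$ contains that of every subquotient of every $\p H^iK$. Subquotients of constructible perverse sheaves are constructible.

We identify $\mathfrak g^*$ with $\mathfrak g$ by an invariant form. Let $\Lambda=G\times\NC\subset T^*G$, a closed set stable under left and right translations. Put $m(g,h)=gh$ and $\mu(g,h)=hg$.

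\begin{lemma}\label{lem:av}
\begin{enumerate}
\item Let a connected Lie group $H$ act on $G$ by translations or by conjugation. Averaging over $H$, with or without supports, preserves the property of having singular support in $\Lambda$.
\item For complexes $K$ on $G\times G$ which are locally constant along the orbits of $(g,h)\mapsto(gb,b^{-1}h)$, $b\in B$, we have $m_!K\simeq m_*K[-d]$ functorially.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The inverse image under the action map has singular support in $T^*H\times\Lambda$. The manifold $H$ is the product of a vector space and a compact manifold. Apply the estimates for direct images along these two factors, namely Tamarkin's \cite[Theorem 1.16]{GS} and \cite[Proposition 5.4.4]{KS}.

(2) By the Iwasawa decomposition, $B$ has a closed subgroup diffeomorphic to $\mathbb R^d$ which is cocompact in $G$. The complex $K$ descends to the quotient of $G\times G$ by this subgroup, and this quotient is proper over $G$.
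\end{proof}

\subsection{The Hecke category}

Let $\HC$ be the category of complexes on $G$ which are locally constant along the cells $j_w:BwB\to G$. Its product is $X*Y=m_!(X\boxtimes Y)$. Let $\LC_w$ be the $!$-direct image of the constant sheaf on the universal cover of $BwB$, and put
\[
\Delta_w=j_{w!}\LC_w[2\dim B+l(w)],\qquad
\nabla_w=j_{w*}\LC_w[2\dim B+l(w)].
\]
We recall some facts from \cite{Ta,EE}, pulled back from $G/U$ to $G$. They do not depend on the centre of $G$.

The unit is $\one=\Delta_1=\nabla_1$. The $\Delta_w$ are compact generators of the unbounded version of $\HC$. When lengths add, $\Delta_v*\Delta_w\simeq\Delta_{vw}$ and $\nabla_v*\nabla_w\simeq\nabla_{vw}$. The inverse of $\Delta_w$ is $\nabla_{w^{-1}}$. For a simple reflection $s$ with coroot $\alpha^\vee$, the fibre $\Xi_s$ of $\nabla_s\oplus\one\to\one/(e^{\alpha^\vee}-1)$ fits into triangles
\begin{equation}\label{eq:xi}
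\Delta_s\to\Xi_s\to\one\rightsquigarrow,\qquad
\one\to\Xi_s\to\nabla_s\rightsquigarrow .
\end{equation}
So for a word $X=s_1\cdots s_n$, the product $\Xi_X=\Xi_{s_1}*\cdots*\Xi_{s_n}$ has a $\Delta$-filtration and a $\nabla$-filtration. It follows that $\RHom(\Xi_X,\Xi_Y)$ lies in degree $0$ and is obtained from $\EM=\ZM$ by extension of scalars.

For an \emph{adjoint} group and $\EM=\ZM$, we have the following theorem \cite[\S1.5 and Section 6]{EE}. Let $\VM$ restrict a complex to the opposite unipotent group $U^-$, and take the stalk at $1$ of the vanishing cycles of a nondegenerate character. With the left and right monodromy actions, $\VM$ is a monoidal functor to complexes of $R$-bimodules. It sends $\Xi_s$ to $R\otimes_{R^s}R$, and it is fully faithful on the $\Xi_X$. We need the simply connected version.

\begin{proposition}\label{prop:soergel}
The full monoidal subcategory of $\HC$ formed by the $\Xi_X$ is equivalent to $\EM\otimes\BS$. Left multiplication by $e^\lambda$, for $\lambda\in Q^\vee$, corresponds to left monodromy.
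\end{proposition}

\begin{proof}
We may take $\EM=\ZM$. Let $q$ be the map to the adjoint group. The functor $q_!$ is monoidal and preserves the $\Xi_s$, and
\[
\Hom(q_!\Xi_X,q_!\Xi_Y)=\bigoplus_{z\in Z(G)}\Hom(\Xi_X,z_*\Xi_Y).
\]
This grading by $Z(G)\simeq P^\vee/Q^\vee$ is compatible with composition and convolution. On $\End(q_!\one)=R$ it is the standard one. Since $q^{-1}(U^-)=Z(G)\times U^-$, the module $\VM(q_!\Xi_X)=R_X$ has a compatible grading, which we call geometric. Multiplication by $e^\lambda$ in any tensor factor comes from a homogeneous morphism $1*e^\lambda*1$. So the geometric grading makes $R_X$ a graded module over the ring $R_X$ with its standard grading.

We claim that $1\in R_X$ is geometrically homogeneous. Let a character $\chi$ of $Z(G)$ act on $\CM\otimes R_X$ by $\sigma$ through the geometric grading, and by $\sigma'$ through the standard one. Then $u=\sigma(1)$ is a unit, and $\prod_{k=0}^{|Z(G)|-1}\sigma'^k(u)=1$. The graded ring homomorphisms
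\[
r_0\otimes\cdots\otimes r_n\longmapsto r_0\,v_1(r_1\,v_2(r_2\cdots)),\qquad v_i\in\{1,s_i\},
\]
to $\CM\otimes R$ are jointly injective, and they all agree after augmentation. Each sends $u$ to a unit $ce^\lambda$, and the product relation forces $\lambda=0$. Hence $u$ is a constant, which proves the claim.

The two gradings of $R_X$ therefore differ by a shift. Multiplying the isomorphisms $\VM(q_!\Xi_s)\simeq R_s$ by suitable $e^\lambda$, we make this shift the same for each $s$ as for the empty word. The multiplication maps $R_s\to R$ then have geometric degree $0$. So do their tensor products $R_X\to R$, which send $1$ to $1$. Hence the shift is independent of $X$, and the two notions of degree agree on morphisms.
\end{proof}

From now on we write $X$ for $\Xi_X$.

\section{Character sheaves}\label{sec:char}

\subsection{Induction and restriction}

Let $\CC=\CC(G)$ be the category of weakly constructible perverse sheaves on $G$ which are equivariant for conjugation and have singular support in $\Lambda$. It is stable under subquotients and direct sums. The singular supports lie in the algebraic Lagrangian $\{(g,y)\in\Lambda\mid gy=y\}$, so a single algebraic stratification serves for all objects.

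For a parabolic subgroup $P=LU_P$, with inclusion $i:P\to G$ and projection $\pi:P\to L$, put $\Res_L=\pi_*i^!$ and ${}'\!\Res_L=\pi_!i^*$. On equivariant derived categories, parabolic induction $\Ind_L$ is left adjoint to $\Res_L$ and right adjoint to ${}'\!\Res_L$. We omit $P$ from the notation.

Let $L^\reg$ be the set of elements of $L$ whose semisimple part has its centralizer in $L$. This open set meets every coset of $Z(L)^\circ$. Conjugation gives a smooth map $G\times L^\reg\to G$ and an isomorphism $U_P\times L^\reg\simeq\pi^{-1}(L^\reg)$. Hence, for $F$ equivariant,
\begin{equation}\label{eq:reg}
(\Res_LF)|_{L^\reg}\simeq F|_{L^\reg}[-2\dim U_P]\simeq({}'\!\Res_LF)|_{L^\reg}.
\end{equation}

\begin{lemma}\label{lem:res}
Let $F\in\CC$. The averages of $F$ under right translation by $U_P$ are locally constant along right cosets $gZ(L)^\circ$, and so are $\Res_LF$ and ${}'\!\Res_LF$. The three functors above restrict to exact functors between $\CC(G)$ and $\CC(L)$.
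\end{lemma}

\begin{proof}
By Lemma \ref{lem:av}, a covector in the singular support of an average is nilpotent. It also lies in $\mathfrak u_P^\perp=\mathfrak p$, so it is orthogonal to $\Lie Z(L)$. This gives the local constancy, which passes to the restrictions by base change. Perversity and the condition on singular support can now be checked on $L^\reg$, where they follow from \eqref{eq:reg}.

For $F'\in\CC(L)$, the covectors in the singular support of $i_*\pi^*F'$ lie in $\NC_L+\mathfrak u_P$. The complex $\Ind_LF'$ is a proper direct image of the family of conjugates of this complex, so it has singular support in $\Lambda$. Its perverse cohomology thus lies in $\CC$, and the two adjunctions force it to be concentrated in degree $0$.
\end{proof}

An object is \emph{cuspidal} if all its proper restrictions vanish. By \eqref{eq:reg}, the elements of its support have isolated semisimple parts, so they form finitely many orbits of $G\times Z^\circ$. By exactness, the cokernel of the counit
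\begin{equation}\label{eq:counit}
\bigoplus_{L\ne G}\Ind_L\Res_LF\longrightarrow F
\end{equation}
is cuspidal. Here the sum is over standard Levi subgroups.

\subsection{Germs}\label{ss:germs}

Let $t\in T$ and $H=C_G(t)$. Let $\Omega\subset\mathfrak h$ consist of the elements whose semisimple part is conjugate into a sufficiently small $W$-stable ball of $\Lie T$. The map $(g,x)\mapsto g\,t\exp(x)g^{-1}$ identifies $G\times^H\Omega$ with an open set $V_t\subset G$. Let $\GC_t$ be the category of constructible equivariant perverse sheaves on $V_t$ with singular support in $\Lambda$. Then
\begin{equation}\label{eq:germ}
\GC_t\simeq\Perv_H(\NC_H,\EM).
\end{equation}
Indeed, the differential of $\exp$ at $x$ is the identity on the centralizer of $x$. So $\GC_t$ is the category of equivariant perverse sheaves on $\Omega$ whose singular support consists of commuting pairs $(x,y)$ with $y$ nilpotent. For such pairs $\langle x,y\rangle=0$. These sheaves are therefore locally constant along rays, and extend uniquely to conic sheaves on $\mathfrak h$. The Fourier--Sato transform turns the condition on $y$ into support in $\NC_H$ \cite[Theorem 5.5.5, Proposition 10.3.18]{KS}.

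Induction and restriction are local over $T/W$. The set $V_t\cap L$ is the disjoint union of the analogous open sets of $L$, for $t'\in W_L\backslash Wt$. On the piece indexed by $t'$, the exponential identifies our functors with those of the Lie algebras of $C_L(t')\subset C_G(t')$; see \cite{LN}. The latter are exact by the proof of Lemma \ref{lem:res}. The Fourier--Sato transform commutes with induction and preserves cuspidality \cite{Mi}, \cite[Section 2]{AHJR1}.

Every equivariant complex on $G$ has a canonical automorphism $\vartheta$, which acts on the stalk at $g$ by $g\in C_G(g)$. The homotopy $t\exp(cx)$, $0\le c\le1$, inside the centralizer of $t\exp(x)$ shows that
\begin{equation}\label{eq:theta}
\text{$\vartheta$ corresponds under \eqref{eq:germ} to the action of $t\in Z(H)$.}
\end{equation}

\section{Character sheaves as modules}\label{sec:trace}

\subsection{Rotations}

Let $p:G\to G/G$ be the map to the quotient stack. Let $\ch$ be $p_!$, normalized so that
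\[
\RHom(\ch X,F)=\RHom(X,F[d])
\]
for equivariant $F$, where the right side is computed without equivariance. By base change and Lemma \ref{lem:av}, the complex underlying $\ch Y$, for $Y\in\HC$, is
\begin{equation}\label{eq:ch}
m_!\mu^!Y[-d]\simeq m_*\mu^*Y .
\end{equation}
In the coordinates $(g,y)=(g,hg)$, the map $m$ is the conjugation map. The conormal vectors to Bruhat cells are nilpotent, so $\ch Y$ has singular support in $\Lambda$.

The identity $g^{-1}(gh)g=hg$ gives an isomorphism $pm\simeq p\mu$, and hence natural isomorphisms $\tau_{X,Y}:\ch(X*Y)\to\ch(Y*X)$. They satisfy the third relation in \eqref{eq:rel}, because conjugations compose. That relation makes $\tau_{\one,X}$ idempotent, hence the identity. We get a functor $\ch$ on $\EM\otimes\Tr$. The map $\tau_{X,\one}=\tau_{X,\one}\tau_{\one,X}$ comes from conjugating $gh$ by $(gh)^{-1}$. So the twist corresponds to $\vartheta^{\pm1}$, where the sign is a matter of convention and will play no role.

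\begin{proposition}\label{prop:ff}
The functor $\ch$ is fully faithful on $\EM\otimes\Tr$. The ring $\EM\TS$ is Noetherian.
\end{proposition}

\begin{proof}
For words $X,Y$, consider the maps
\begin{multline}\label{eq:coend}
\int^{X_1,X_2}\Hom(X_2X_1,Y)\otimes\Hom(X,X_1X_2)\\
\longrightarrow\EM\otimes\Hom_\Tr(X,Y)\longrightarrow\Hom(\ch X,\ch Y).
\end{multline}
The coend is the tensor product over two copies of $\EM\otimes\BS$, and the first map is $f\otimes g\mapsto f\tau_{X_1,X_2}g$. We show that the first map is onto and that the composite is bijective.

The ring $R$ is free over $R^s$ with basis $1,e^\omega$, where $\omega$ is the corresponding fundamental coweight. It is a Frobenius extension, with a form which may be chosen of degree $0$. So every word has a dual in $\BS$. A morphism $\phi:X_2X_1\to Y_1Y_2$ can thus be written $(1\otimes\psi)(\eta\otimes1)$, with $\eta:\emptyset\to Y_1Y_1^\vee$. By \eqref{eq:rel},
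\[
\tau_{Y_1,Y_2}\,\phi\,\tau_{X_1,X_2}
=(\psi\otimes1)\,\tau_{X_1Y_1,\,Y_1^\vee X_2}\,(1\otimes\eta\otimes1).
\]
Hence one rotation is always enough, and the first map is onto.

The complex $\mu^!Y$ is locally constant along the orbits of $(g,h)\mapsto(gb,b'h)$. Let $K\to\mu^!Y$ be its $*$-average under $(g,h)\mapsto(ug,hu')$, for $u,u'\in U$. Then $K$ lies in the Hecke category of $G\times G$. Since $m^*X$ is invariant under the last action, Lemma \ref{lem:av}(2) gives
\[
\RHom(X,m_!K)\simeq\RHom(X,m_!\mu^!Y)=\RHom(\ch X,\ch Y).
\]
The $X_1\boxtimes X_2$ are compact generators of that Hecke category, with morphisms only in degree $0$. By derived Morita theory \cite{Ke}, it is the derived category of modules over the category they form. The object $K$ corresponds to
\[
\RHom(X_1\boxtimes X_2,K)=\RHom(X_2*X_1,Y),
\]
a module in degree $0$. The functor $\RHom(X,m_!-)$ preserves direct sums. It is therefore the derived tensor product with $\RHom(X,X_1*X_2)$, again a module in degree $0$. Taking $H^0$, we get an isomorphism from the coend to $\Hom(\ch X,\ch Y)$. It is the composite \eqref{eq:coend}, since the base change map $m_!\mu^!\to p^!p_!$ is adjoint to $p_!m_!\simeq p_!\mu_!$.

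In the last argument we could have used only reduced words $X_1,X_2$. The Noetherian ring $\EM[Q^\vee]^W$ acts centrally on $\EM\otimes\Tr$, and the morphism spaces of $\EM\otimes\BS$ are finite over it. Hence so is $\EM\TS$.
\end{proof}

\subsection{Projective generators}

\begin{proposition}\label{prop:exact}
Let $F\in\CC$, and put $h(X)=\RHom(\ch X,F)$.
\begin{enumerate}
\item For every word $X$, the complex $h(X)$ lies in degree $0$.
\item If $h(X_C)=0$ for all classes $C$, then $F=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) It suffices to prove that $h(\Delta_w)$ lies in degrees $\le0$ and $h(\nabla_w)$ in degrees $\ge0$. We use induction on $l(w)$ and the isomorphism $h(X*Y)\simeq h(Y*X)$.

Both complexes are unchanged if $w$ is replaced by a conjugate $sws$ of the same length. By \eqref{eq:xi}, $\Delta_s*\Delta_s$ is an iterated extension of $\Delta_s[-1]$, $\Delta_s$ and $\one$. Likewise $\nabla_s*\nabla_s$ is an iterated extension of $\nabla_s[1]$, $\nabla_s$ and $\one$. So if $l(sws)<l(w)$, the assertion follows from those for $ws$ and $sws$. By \cite[Theorem 3.2.9]{GP}, we may therefore assume that $w$ has minimal length in its class.

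Then $w$ is elliptic, and of minimal length, in the parabolic subgroup generated by its letters \cite[\S3.1]{GP}. Let $L$ be the corresponding Levi subgroup. The functor $i_*\pi^!$ embeds the Hecke category of $L$ in $\HC$, and
\begin{equation}\label{eq:levi}
h(i_*\pi^!X)=\RHom(\ch_LX,\Res_LF).
\end{equation}
By Lemma \ref{lem:res}, we may assume that $w$ is elliptic in $W$.

Put $\Sigma_0=(U\cap\dot wU^-\dot w^{-1})\dot w$, an affine space of dimension $l(w)$, and $\Sigma=T\Sigma_0$. By a theorem of He and Lusztig \cite[0.1, Theorem 3.6]{HL}, conjugation is an isomorphism $U\times\Sigma\simeq BwB$. A covector at $g\in BwB$ which is conormal to both the cell and the conjugacy class lies in $\Lie C_U(g)=0$. Hence the conjugation map $G\times\Sigma\to G$ is smooth.

Since $w$ is elliptic, conjugation by $T$ and translation by $Z^\circ$ identify the universal cover of $\Sigma$ with $\Lie T\times\Sigma_0$. The inverse image of $F$ is constant along $\Lie T$. It follows that $F_0=F|_{\Sigma_0}[l(w)-d]$ is perverse. Using $j_w^!F=j_w^*F[2l(w)-2\nu]$, we find
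\begin{equation}\label{eq:slice}
h(\Delta_w)=R\Gamma(\Sigma_0,F_0).
\end{equation}
This lies in degrees $\le0$ by Artin's theorem.

By \eqref{eq:ch}, $\ch\nabla_w$ is the $*$-direct image under $G\times\Sigma\to G$ of a local system, shifted by $2\dim B+l(w)=\dim(G\times\Sigma)$. Artin's theorem gives $\ch\nabla_w\in\p D^{\le0}$. So $h(\nabla_w)$ lies in degrees $\ge0$.

(2) Elements $w,w'$ of minimal length in the same class are strongly conjugate \cite[Theorem 3.2.9]{GP}. This means that they are linked by steps $wv=vw'$ in which lengths add. As $\Delta_v$ is invertible, $h(\Delta_w)\simeq h(\Delta_{w'})$. The $\Delta$-filtration of $X_C$ has one term of the length of $X_C$, and its other terms are shorter. So the induction in (1) shows that $h(\Delta_w)=0$ for all $w$.

Let $F^U$ be the $*$-average of $F$ under right translation by $U$. By Lemma \ref{lem:res} and equivariance for conjugation by $B$, it lies in $\HC$. It is right orthogonal to all $\Delta_w$, so it is zero.

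Let $\mathcal S$ be the Springer sheaf on $\UC$. Then $m_*(F\boxtimes\mathcal S)=0$. Indeed, this direct image factors through the map $(g,u,B')\mapsto(gu,B')$, where $u$ is a unipotent element of the Borel subgroup $B'$. Locally in $B'$, the direct image under that map is a family of conjugates of $F^U$.

Now $\mathcal S$ surjects onto the skyscraper sheaf at $1$, with stalk $H^{2\nu}(G/B)=\EM$. If $\mathcal S'$ is the kernel, then $F\simeq m_*(F\boxtimes\mathcal S')[1]$. By Artin's theorem $F\in\p D^{\le-1}$, so $F=0$. (Convolution with $\mathcal S$ is the device of \cite{MV}; here Artin's theorem replaces the decomposition theorem.)
\end{proof}

Put $\PC=\bigoplus_C\p H^0\ch X_C$ and $\HM(F)=\Hom(\PC,F)$.

\begin{theorem}\label{th:trace}
We have $\End\PC=\EM\TS$, and $\HM$ is an equivalence from $\CC$ to the category of all $\EM\TS$-modules.
\end{theorem}

\begin{proof}
The perverse cohomology of $\ch X$ lies in $\CC$. So Proposition \ref{prop:exact}(1) shows that $\ch X\in\p D^{\le0}$, that $\p H^0\ch X$ is projective in $\CC$, and that
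\[
\Hom(\p H^0\ch X,\p H^0\ch Y)=\Hom(\ch X,\ch Y).
\]
The reduction to \eqref{eq:levi} and \eqref{eq:slice} shows that $\HM$ preserves direct sums. By Proposition \ref{prop:exact}(2), $\PC$ is a compact projective generator. Its endomorphism ring is given by Proposition \ref{prop:ff}.
\end{proof}

In particular, every word is a retract of a finite sum of words $X_C$. Modules over $\TS$ and modules over the category $\Tr$ are therefore the same thing.

\section{Trivial monodromy}\label{sec:mon}

Let $\CC_1\subset\CC$ consist of the $F$ such that $\Res_LF$ is equivariant for translation by $Z(L)^\circ$, for every Levi subgroup $L$, including $G$. By Lemma \ref{lem:res}, this means that the monodromy action of $X_*(Z(L)^\circ)$ on $\Res_LF$ is trivial. The subcategory $\CC_1$ is stable under subquotients, direct sums and restriction.

\begin{proposition}\label{prop:S}
The functor $\HM$ identifies $\CC_1$ with the category of $\EM\SF$-modules. Constructible objects correspond to finitely generated modules, and $\EM\SF$ is finite over $\EM$.
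\end{proposition}

\begin{proof}
Let $L$ be standard. The lattice $X_*(Z(L)^\circ)$ consists of the $\lambda\in Q^\vee$ fixed by $W_L$. Monodromy commutes with all morphisms. So by \eqref{eq:levi} and Theorem \ref{th:trace} for $L$, such a $\lambda$ acts trivially on $\Res_LF$ if and only if $e^\lambda$ acts trivially on $h(X)$ for all words $X$ of $L$. This is the relation \eqref{eq:mon}.

We show by induction on the semisimple rank that a Noetherian $F\in\CC_1$ is constructible. Each proper restriction of $F$ is a sum of Noetherian, hence constructible, subobjects. The image of \eqref{eq:counit} is thus a sum of constructible subobjects, and being Noetherian it is constructible.

So we may assume that $F$ is cuspidal. It is then equivariant for $G\times Z^\circ$, with finitely many orbits in its support. Let $j$ be the inclusion of an open one. The shifted local system $j^*F$ has finite monodromy group, so it is a union of constructible subobjects $\LC$. The images of the maps $\p j_!\LC\to F$ are constructible, and one of them contains all the others. The quotient by it has smaller support, and we conclude by induction on the support.

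In particular, the object corresponding to the Noetherian module $\EM\SF$ is constructible. Morphisms from it to any constructible object form a finite $\EM$-module. This gives the remaining assertions.
\end{proof}

\begin{lemma}\label{lem:mackey}
Induction sends $\CC_1(L)$ into $\CC_1(G)$.
\end{lemma}

\begin{proof}
Let $F\in\CC_1(L)$ and let $M$ be a Levi subgroup. If $g\in M^\reg$ lies in a conjugate of $P$, then its semisimple part lies in a maximal torus of that conjugate. This torus is contained in $M$, so it contains $Z(M)^\circ$. Thus only the fixed points of $Z(M)^\circ$ in $G/P$ contribute to $\Ind_LF$ over $M^\reg$. They form a finite disjoint union of closed orbits $M\dot wP/P$. Proper base change and \eqref{eq:reg}, applied to $M\subset G$ and to $M\cap{}^wL\subset{}^wL$, give an isomorphism over $M^\reg$ between
\[
\Res_M\Ind_LF\qquad\text{and}\qquad
\bigoplus_w\Ind^M_{M\cap{}^wL}\Res^{{}^wL}_{M\cap{}^wL}{}^wF .
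\]
Every nonzero object of $\CC(M)$ has $Z(M)^\circ$-stable support, which meets $M^\reg$. So both sheaves are intermediate extensions from $M^\reg$, and they are isomorphic. The second is $Z(M)^\circ$-equivariant, because $Z(M)^\circ\subset Z(M\cap{}^wL)^\circ$.
\end{proof}

Call $F\in\CC$ \emph{negligible} if it vanishes near $1$. By local constancy along rays, it then vanishes on $V_1$. Let $\CC_1^c$ be the category of constructible objects of $\CC_1$.

\begin{proposition}\label{prop:germ}
Restriction $\gamma:\CC_1^c\to\GC_1$ identifies $\GC_1$ with the quotient of $\CC_1^c$ by the negligible objects.
\end{proposition}

\begin{proof}
The objects of $\GC_1$ are constant along $\Lie Z^\circ$. We regard them as $Z^\circ$-equivariant sheaves on $V=Z^\circ V_1$. A cuspidal one is supported on $Z^\circ\UC$, which is closed in $G$. We prove two statements by induction on the semisimple rank.

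\emph{Every subobject $E\subset\gamma F$ comes from a subobject of $F$.} For $L\ne G$, the subobject $\Res_LE$ comes from some $F_L\subset\Res_LF$. Let $F'$ be the image of $\bigoplus_L\Ind_LF_L\to F$. Then $\gamma F'\subset E$, and $E/\gamma F'$ is cuspidal by \eqref{eq:counit}. Its extension by zero is a subobject of $F/F'$. The preimage of this subobject in $F$ is the one we want.

\emph{Every $E\in\GC_1$ comes from $\CC_1^c$.} For $L\ne G$, extend $\Res_LE$ to $F_L\in\CC_1^c(L)$. By Lemma \ref{lem:mackey} and the first statement, the image of $\bigoplus_L\Ind_L\Res_LE\to E$ is $\gamma F'$ for a quotient $F'\in\CC_1^c$ of $\bigoplus_L\Ind_LF_L$. The sheaves $E$ and $F'$ agree on $V\setminus Z^\circ\UC$. Glue $E$ on $V$ to $F'$ on $G\setminus Z^\circ\UC$. The result $F$ is $Z^\circ$-equivariant, and it contains $F'$ with cuspidal quotient. So it has the same proper restrictions as $F'$, and lies in $\CC_1^c$.

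The functor induced on the quotient category is therefore faithful and essentially surjective. To see that it is full, apply the first statement to the graph of a morphism.
\end{proof}

\section{The twist}\label{sec:twist}

In this section $\EM=\ZM$. Our aim is to recognize negligible objects from their modules.

\subsection{Local projectivity}

\begin{proposition}\label{prop:local}
For $t\in T$, the functor $\HM_t=\Hom(\PC|_{V_t},-)$ from $\GC_t$ to $\TS$-modules is exact.
\end{proposition}

\begin{proof}
For a word $X$ and $F\in\GC_t$, put $h^i(F)=\Hom(\ch X|_{V_t},F[i])$. As $\ch X\in\p D^{\le0}$, it suffices to show that $h^i=0$ for $i>0$. We use induction on the semisimple rank.

Suppose first that $F$ is induced from $V_t\cap L$, with $L\ne G$. The complex $K={}'\!\Res_L\ch X$ lies in $\p D^{\le0}$. By adjunction, $\Hom(K,F'[i])=0$ for $F'\in\CC(L)$ and $i>0$. Choose a map to $K$ from a direct sum of objects $\ch_LX'$ which is onto on $\p H^0$. Its cone is bounded, with perverse cohomology in $\CC(L)$ in negative degrees. So the cone receives no nonzero map from $K$, and $K$ is a direct summand of the sum. Adjunction and the induction hypothesis give $h^i(F)=0$ for $i>0$.

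Suppose next that $F\ne0$ is killed by all proper restrictions. Then $t$ is isolated. Let $Y$ be the closed set of elements whose semisimple part is conjugate to $t$, and let $\mathfrak z=\Lie Z^\circ$. The map $\kappa:\mathfrak z\times Y\to Z^\circ Y$, $(z,y)\mapsto\exp(z)y$, is a covering of a closed subvariety. The sheaf $F$ has the form $\ZM_D\boxtimes F_1$ on $D\times Y$, for a ball $D\subset\mathfrak z$. The sheaf $\tilde F=\kappa_*(\ZM_{\mathfrak z}\boxtimes F_1)$ lies in $\CC$. Since $\kappa^*X$ is constant along $\mathfrak z$, we have $h^i(F)=\Hom(\ch X,\tilde F[i])$. This vanishes for $i>0$ by Proposition \ref{prop:exact}.

Finally, $h^i(F)=\Hom(X|_{V_t},F[d+i])$ is computed among sheaves on a manifold, a category of finite global dimension. So $h^i=0$ on all of $\GC_t$ for large $i$. Suppose that $i>0$ and $h^{i+1}=0$. Then $h^i$ vanishes on quotients of sums of induced objects, and on cuspidal objects. By \eqref{eq:counit} it vanishes on $\GC_t$. We conclude by descending induction on $i$.
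\end{proof}

\subsection{Central elements and cuspidal sheaves}

Let $H$ be a connected reductive group. Choose a cyclotomic field large enough for all the component groups below, with ring of integers $\mathfrak o$, and a residue field $k$ of $\mathfrak o$ of characteristic $\ell$. Sheaves over $\mathfrak o$ or $k$ are also regarded as $\ZM$-sheaves. A cuspidal simple sheaf in characteristic $0$ has a torsion-free $\mathfrak o$-form, which is cuspidal because restriction is exact.

We use three results on cuspidal pairs over $k$.
\begin{enumerate}
\item[(C1)] The orbit of a cuspidal pair is distinguished \cite[Proposition 2.6]{AHJR2}.
\item[(C2)] For a simply connected semisimple group and a good prime $\ell$, the cuspidal pairs are the reductions of those in characteristic $0$ \cite[Theorem 1.5]{AHJR3}. For $SL_n$, the latter have faithful central characters \cite[\S10.3]{Lu}.
\item[(C3)] No cuspidal pair has trivial central character in type $E_6$ if $\ell\ne3$, or in type $E_7$ if $\ell\ne2$ \cite[Table 1.1]{AHJR3}.
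\end{enumerate}

\begin{lemma}\label{lem:centre}
Let $H$ be semisimple, and let $C\in\Perv_H(\NC_H,k)$ be simple and cuspidal. Then $C$ is a subquotient of $\Ind_MC'$, for a torsion-free cuspidal $C'$ on a Levi subgroup $M$ such that $Z(M)^\circ\cap Z(H)$ is an $\ell$-group.
\end{lemma}

\begin{proof}
The sheaf $C$ occurs in the reduction of an $H$-equivariant simple sheaf $E$ in characteristic $0$, with the same support. Write the simply connected cover of $H$ as a product of quasi-simple groups $H_i$, and correspondingly $C=\boxtimes C_i$ and $E=\boxtimes E_i$.

If $\ell$ is odd and $H_i$ has type $B$, $C$ or $D$, use (C2) to replace $E_i$ by a cuspidal lift of $C_i$. Since $Z(H_i)$ is a $2$-group, this does not change the central character, so $E$ stays $H$-equivariant.

By \cite{Lu}, each $E_i$ is a summand of a sheaf induced from a cuspidal one on a Levi subgroup $M_i$. For the factors just considered, $M_i=H_i$. For the others, $Z(M_i)^\circ\cap Z(H_i)$ acts trivially on $E_i$, hence on $C_i$. The kernel of the central character of $C_i$ is an $\ell$-group: either $Z(H_i)$ is one, or (C2) or (C3) applies. We take for $M$ the image of $\prod M_i$.
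\end{proof}

\begin{proposition}\label{prop:serre}
Let $t\in Z(H)$, and let $\KC$ be a Serre subcategory of $\Perv_H(\NC_H,\ZM)$ with the following properties.
\begin{enumerate}
\item[(a)] For every $F$, the image $(t-1)F$ lies in $\KC$.
\item[(b)] If $F$ is torsion-free and $F/pF\in\KC$ for some prime $p$, then $F\in\KC$.
\end{enumerate}
Then $\Ind_MC\in\KC$ for every Levi subgroup $M$ with $t\notin Z(M)^\circ$ and every simple cuspidal $C\in\Perv_M(\NC_M,\ZM)$.
\end{proposition}

\begin{proof}
The preimage of $\KC$ under $\Ind_M$ satisfies the same hypotheses. So by induction on the semisimple rank the assertion holds for $M\ne H$. For $M=H$, we divide by $Z(H)^\circ$ and assume that $H$ is semisimple and $t\ne1$. The sheaf $C$ is killed by a prime $\ell$. After extending scalars and taking a simple subquotient, we may assume that $C=\ic(x,\sigma)$ is a simple cuspidal $k$-sheaf.

\emph{First case: $\ell$ divides the order of $t$.} By (C1), $C_H(x)^\circ$ is unipotent, so $\langle t\rangle$ embeds in $A_H(x)$. The projective cover of $\sigma$ is free over the Sylow $\ell$-subgroup of $\langle t\rangle$. By Brauer reciprocity, $\sigma$ occurs in the reduction of an ordinary irreducible representation $\rho$ on which $t$ acts by a scalar $\zeta\ne1$. Let $F$ be a torsion-free $\mathfrak o$-form of $\ic(x,\rho)$. Then $F\simeq(t-1)F\in\KC$, and $C$ is a subquotient of $F$.

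\emph{Second case: the order of $t$ is prime to $\ell$.} Choose $M$ and $C'$ as in Lemma \ref{lem:centre}. Then $t\notin Z(M)^\circ$. Let $p$ be a prime dividing the order of $t$. The composition factors of $C'/pC'$ are cuspidal. So $\Ind_M(C'/pC')\in\KC$, by induction if $M\ne H$, and by the first case for the prime $p$ if $M=H$. By (b), $\Ind_MC'$ lies in $\KC$, and so does its subquotient $C$.
\end{proof}

\subsection{The ideal $J$}

\begin{theorem}\label{th:J}
An object $F\in\CC_1$ is negligible if and only if $\HM(F)J=0$.
\end{theorem}

\begin{proof}
Supports of objects of $\CC$ are unions of strata of one finite stratification. So the union of the supports of the negligible objects is closed and does not contain $1$. By recollement, $\PC$ has a largest negligible quotient. Its kernel corresponds to a two-sided ideal $J_0\subset\TS$, and an object of $\CC$ is negligible if and only if its module is killed by $J_0$.

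Negligible objects are stable under extensions, so $J_0^2=J_0$. By \eqref{eq:theta} with $t=1$, the object $(\theta-1)\PC$ is negligible, so $(\theta-1)J_0=0$. Hence $J_0\subset J$, which proves the ``if'' part.

Conversely, let $F\in\CC_1$ be negligible. By Proposition \ref{prop:S} we may assume it constructible. The sets $V_t$ cover $G$, so $\HM(F)$ embeds in $\prod_t\HM_t(F|_{V_t})$. Fix $t$, put $H=C_G(t)$, and let
\[
\KC=\{E\in\GC_t\mid\HM_t(E)J=0\}.
\]
We have to show that $F|_{V_t}\in\KC$.

By Proposition \ref{prop:local} and $J^2=J$, the subcategory $\KC$ is a Serre subcategory. We view it in $\Perv_H(\NC_H,\ZM)$ through \eqref{eq:germ}. It satisfies (a), by exactness, \eqref{eq:theta} and $(\theta-1)J=0$. It also satisfies (b). Indeed, if $E$ is torsion-free and $E/pE\in\KC$, then $E/p^nE\in\KC$ for all $n$. So every morphism in $\HM_t(E)J$ has its image in $\bigcap_np^nE=0$.

Let $E$ be a simple subquotient of $F|_{V_t}$. Choose a Levi subgroup $M$ of $H$, minimal such that the corresponding restriction of $E$ is nonzero. By adjunction, $E$ is a quotient of $\Ind_MC$ for a simple cuspidal $C$. Put $L=C_G(Z(M)^\circ)$, so that $C_L(t)=M$. By \S\ref{ss:germs}, for a suitable parabolic subgroup the support of $\Res_LF$ contains $t$. This support is stable under $Z(M)^\circ\subset Z(L)^\circ$ by Lemma \ref{lem:res}. It does not contain $1$, because $F$ vanishes on $V_1$. Hence $t\notin Z(M)^\circ$, and $E\in\KC$ by Proposition \ref{prop:serre}.

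So all subquotients of finite length of $F|_{V_t}$ lie in $\KC$. This applies to its torsion subobject, and to the reduction modulo a prime of its torsion-free quotient. By (b), $F|_{V_t}\in\KC$.
\end{proof}

\section{Decomposition matrices}\label{sec:dec}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{th:main}]
Proposition \ref{prop:S} gives the finiteness of $\SF$ and the equivalence $\CC_1^c\simeq\mathrm{mod}\text{-}\EM\SF$. By Proposition \ref{prop:germ} and \eqref{eq:germ}, the quotient by the negligible objects is $\Perv_G(\NC,\EM)$. An object of $\CC_1$ over $\EM$ is also an object of $\CC_1$ over $\ZM$, with the same $\TS$-module by adjunction. So Theorem \ref{th:J} identifies the negligible objects with the modules killed by $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dec}]
Let $f$ be a primitive idempotent of $\OM\SF$. It lies in the ideal generated by $J$ if and only if $J$ does not kill the simple top of $f\OM\SF$. Hence $J$ and $\e$ kill the same simple modules. Both are idempotent, so they kill the same modules of finite length, and then the same finitely generated modules. The quotient in Theorem \ref{th:main} for $\EM=\OM$ is therefore $\mathrm{mod}\text{-}\AS$, through $M\mapsto M\e$.

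On both sides, the category over $\FM$ consists of the objects killed by a uniformizer $\varpi$, and the category over $\KM$ is obtained by inverting $\varpi$. On both sides, the modular reduction of a torsion-free object is the cokernel of $\varpi$. This gives the other two equivalences and the equality of decomposition numbers.

Since $\tau_{\emptyset,\emptyset}=1$, the identity of the empty word lies in $J$, so $\e_0\in\AS$. By \eqref{eq:levi}, the functor $F\mapsto\HM(F)\e_0$ on $\CC_1$ is represented by $\Ind_T\OM_T[r]$, which lies in $\CC_1$ by Lemma \ref{lem:mackey}. Its germ at $1$ is the Grothendieck sheaf of $\mathfrak g$. The Fourier transform of that sheaf is the Springer sheaf, whose endomorphism ring is $\OM W$ \cite[Section 4]{J}.

So $\e_0\AS$ corresponds to the Springer sheaf, and $M\mapsto M\e_0$ is the functor of morphisms from it. This functor sends $\ic(\Psi_\EM(E))$ to $E$, because the latter is the Fourier transform of the intermediate extension of the local system $E$ on the regular semisimple set. The last assertion follows.
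\end{proof}

\subsection{Labels}\label{ss:labels}

The simple reflections can be located in $\e_0\SF\e_0$ without geometry. For a simple reflection $s$, let $\mathfrak b_s\subset\e_0(\QM\SF)\e_0=\QM W$ be spanned by the composites $\emptyset\to s\to\emptyset$ built from bimodule maps and rotations of words in the letter $s$ alone.

\begin{proposition}
We have $\mathfrak b_s=\QM(1-s)$. Thus $(1-s)/2$ is the only nonzero idempotent in $\mathfrak b_s$.
\end{proposition}

\begin{proof}
The isomorphism \eqref{eq:levi} respects rotations, which for words of $L$ are conjugations by elements of $P$. Restriction also respects the Weyl group actions, as one sees on regular semisimple elements. So we may replace $G$ by the Levi subgroup of $s$.

Then $\mathfrak b_s$ is an ideal of $\QM\langle s\rangle$. Let $F$ be the intermediate extension attached to a character of $\langle s\rangle$. Since $F$ is simple, $\mathfrak b_s$ acts nontrivially on this character if and only if $h(\Xi_s)\ne0$. By \eqref{eq:xi} and \eqref{eq:slice}, $\dim h(\Xi_s)=1+\chi(\Sigma_0,F_0)$, where $\Sigma_0\simeq\CM$ is Steinberg's section of $SL_2$.

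For the trivial character, $F_0=\QM[1]$ and the dimension is $0$. For the sign character, $F_0$ is the extension by zero of a shifted local system of rank one on $\CM\setminus\{\pm2\}$, and the dimension is $2$.
\end{proof}

The rows with $M\e_0\ne0$ are therefore labelled by the ordinary Springer correspondence. For an adjoint exceptional group these are all the rows, apart from the single cuspidal one in types $G_2$, $F_4$ and $E_8$ \cite{Lu}. The columns are then labelled by block triangularity \cite[\S2.1]{J}. In the column $(y,\sigma)$, the orbit of $y$ is the smallest one carrying a nonzero entry, and the entries on that orbit are the decomposition numbers $d^{A_G(y)}_{\rho,\sigma}$, which determine $\sigma$.

\end{document}
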